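\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{mdframed}
\usepackage[utf8]{inputenc}
\usepackage{thmtools,thm-restate}

\newcommand{\eps}{\varepsilon}
\newcommand{\TreeAppx}{\textsc{TreeAppx}}
\newcommand{\Tree}{\mathrm{Tree}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\Find}{\mathrm{Find}}
\newcommand{\Grow}{\mathrm{Grow}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PTIME}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{NP-hardness of automating\\ tree-like resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

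\begin{document}
\maketitle

\begin{abstract}
Tree-like resolution is the proof system underlying the DPLL algorithm. A refutation in this system can be found in time quasi-polynomial in the size of the shortest one [Beame and Pitassi, FOCS'96]. Polynomial time has been ruled out only under hypotheses not known to follow from $\PTIME\neq\NP$, such as the intractability of $\mathrm{W[P]}$ [Alekhnovich and Razborov, FOCS'01]. We settle the question: tree-like resolution is automatable if and only if $\PTIME=\NP$. In fact, for every constant $c$, it is $\NP$-hard to tell whether a 3-CNF formula of size at most $n$ has a refutation of size at most $n$ or requires size more than $n^c$. The same holds for tree-like $k$-DNF resolution, for every fixed $k$. The gap cannot be made superpolynomial unless $\NP$ has subexponential algorithms, because we also show how to find a refutation of size $n^c$ in time $2^{n^{O(1/c)}}$, for all $c\geq 3$.
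\end{abstract}

\section{Introduction}\label{sec:introduction}
Let $F$ be an unsatisfiable CNF formula. The simplest way to refute $F$ is to pick a variable, try both of its values, and continue until a clause is falsified on every branch. This is the DPLL algorithm, and the search trees it produces are the tree-like resolution refutations of $F$. The size of the tree depends heavily on the choice of the variables. Write $\Tree(F)$ for the smallest possible size, and put $n=|F|+\Tree(F)$.

Following Bonet, Pitassi and Raz~\cite{BPR}, tree-like resolution is called \emph{automatable} if some refutation of $F$ can always be found in time polynomial in $n$. In other words, one asks for an efficient branching rule which is never more than polynomially worse than the best one. Beame and Pitassi~\cite{BP} showed that time $n^{O(\log n)}$ suffices. This paper determines when the exponent can be made constant.

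\subsection{Previous work and our results.}
Alekhnovich, Buss, Moran and Pitassi~\cite{ABMP} proved that it is $\NP$-hard to approximate the size of the shortest refutation within a factor of $2^{\log^{1-o(1)}n}$, which is too small to exclude automatability. Alekhnovich and Razborov~\cite{AR} excluded it under a hypothesis from parameterized complexity, later weakened to $\mathrm{W[P]}\neq\mathrm{FPT}$~\cite{EGG}. Explicit superpolynomial lower bounds were then derived from the exponential time hypothesis (ETH) by Mertz, Pitassi and Wei~\cite{MPW} and by de Rezende~\cite{dR}. Carenini and de Rezende~\cite{CdR} obtained such bounds for tree-like $k$-DNF resolution from the randomized ETH. Refutations of ETH have recently been announced (see~\cite{MIT}), which adds to the interest in weaker assumptions.

For general, dag-like resolution, Atserias and M\"uller~\cite{AM} proved that automatability implies $\PTIME=\NP$, and their method was extended to several other systems~\cite{GKMP,dRGNPRS,Garlik}. Tree-like resolution has stayed out of its reach; see~\cite{AdRKR} for a recent overview. These reductions create an exponential gap, and for tree-like resolution such a gap, together with the algorithm of Beame and Pitassi, would put $\NP$ in quasi-polynomial time.

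We prove that \emph{tree-like resolution is automatable if and only if $\PTIME=\NP$}, already on 3-CNF formulas (Theorem~\ref{thm:main}), and that the same is true of tree-like $k$-DNF resolution for every fixed $k$ (Theorem~\ref{thm:resk}). This does not conflict with the quasi-polynomial algorithm. Its output may have size $n^{\Theta(\log n)}$, so it does not separate $n$ from $n^c$, and we use a separate reduction for every constant $c$. We also show that a gap of this kind is all one can expect. If 3-SAT has no subexponential algorithms, then the time needed to find a refutation of size $n^c$ is $2^{n^{\Theta(1/c)}}$ (Proposition~\ref{prop:algorithm} and Corollary~\ref{cor:tradeoff}).

Our layered clause automata are adapted from the work of Gawrychowski and Straszak~\cite{GS} on the shortest reset word of an automaton. There, an assignment is a word read simultaneously by a collection of layered gadgets. The decisive observation is that a test may query many variables as long as few of its outcomes survive, because the rest of its tree can be compressed. One then picks tests in which the number of surviving outcomes is a tiny power of the gap, that is, tests of small amortized free bit complexity, and repeats them until the remaining costs are negligible. A similar accounting applies to the refutation itself. Under repetition the surviving branches of a search tree multiply, while its depth and the size of the formula grow only polynomially. In~\cite{GS} suitable tests are supplied by the PCP theorem of H\aa stad and Zuckerman. We build ours directly from automata computing algebraic fingerprints, and need no PCP theorem.

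Several other ingredients have a history. A formula which claims that $\phi$ is unsatisfiable, and is refuted by following a satisfying assignment, appears in~\cite{Pudlak,AM}. Turning a gap for a hitting problem into a gap in proof size is the plan of~\cite{AR}. Umans~\cite{Umans} used dispersers to obtain polynomial gaps for problems of this type, and Marx~\cite{Marx} created gaps by running over a family of hash functions, one of which must be injective. Our fingerprints are the expanders of Kalev and Ta-Shma~\cite{KT}, and our lower bounds are weighted adversary arguments in the spirit of~\cite{BGL}.

\subsection{Organization of the paper.}
Section~\ref{sec:preliminaries} contains the definitions and the subexponential algorithm. The hardness result is then developed in three steps. Section~\ref{sec:simple} describes the whole construction and uses the simplest fingerprints to rule out finding refutations of size $n^{2-\eps}$. Section~\ref{sec:main} switches to longer fingerprints and rules out every exponent. Section~\ref{sec:resk} shows that the same formulas remain hard when the algorithm may output a tree-like $k$-DNF refutation. The Appendix proves the property of the longer fingerprints that we use.

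\section{Preliminaries}\label{sec:preliminaries}

\subsection{Refutations.}
A clause is a set of literals, and the size $|F|$ of a CNF formula is the total number of literals in its clauses. A \emph{refutation} of $F$ is a decision tree over the variables of $F$ such that, for every leaf, the answers on the path to that leaf make all literals of some clause false. Its size is the number of leaves, and $\Tree(F)$ is the smallest size of a refutation. Such trees and tree-like resolution refutations can be converted into each other in polynomial time without increasing the number of leaves, see e.g.~\cite{BIW}.

For a partial assignment $\rho$ we write $F|_\rho$ for the restricted formula. Extending $\rho$ never increases $\Tree(F|_\rho)$. \emph{Unit propagation} repeatedly takes a clause with one unset literal and all other literals false, and makes the unset literal true. If it falsifies a clause after $m$ steps, we obtain a refutation with $m+1$ leaves: query the propagated variables in order, and note that every unexpected answer falsifies a clause at once.

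Throughout, $\phi$ denotes a 3-CNF formula with $N\geq 2$ variables and $M\geq 1$ distinct clauses, so $M=O(N^3)$. By adding unused variables we can make $N$ larger than any given constant.

\subsection{Automatability.}
We study the following problem, where $c\geq 1$ is a constant.

\begin{mdframed}
$\TreeAppx(c)$\\
Given an unsatisfiable CNF formula $F$, find a refutation of $F$ of size at most $n^c$, where $n=|F|+\Tree(F)$. The running time is measured as a function of $n$.
\end{mdframed}

Tree-like resolution is automatable exactly when $\TreeAppx(c)$ is solvable in polynomial time for some $c$. If $\PTIME=\NP$ then this is the case, since we can try the size bounds $1,2,\ldots$ in turn and search for a refutation within each.

A \emph{$c$-gap reduction} is a polynomial time algorithm which maps $\phi$ to an unsatisfiable 3-CNF formula $F$ and a number $n_0$, written in unary, such that:
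\begin{enumerate}
\item if $\phi$ is satisfiable then $|F|+\Tree(F)\leq n_0$,
\item if $\phi$ is not satisfiable then $\Tree(F)>n_0^c$.
\end{enumerate}
Such a reduction turns an algorithm for $\TreeAppx(c)$ with a nondecreasing time bound $T(n)$ into an algorithm for 3-SAT. We run it on $F$ for $T(n_0)$ steps, and accept if it returns a correct refutation of size at most $n_0^c$.

\subsection{Subexponential Approximation.}
The algorithms of~\cite{EH,BP} repeatedly look for a variable with one easy side. If we also allow a bounded number of guessed branchings, the output has polynomial size.

\begin{proposition}\label{prop:algorithm}
For every fixed integer $c\geq1$, $\TreeAppx(c+2)$ is solvable in time $2^{O(n^{1/c}\log n)}$.
\end{proposition}

\begin{proof}
Let $F$ have $v$ variables and fix an integer $D\geq 2$. We define procedures $\Find_h(\rho)$ which succeed whenever $\Tree(F|_\rho)\leq D^h$, and which, when they succeed, return a refutation of $F|_\rho$ of size at most $S_h=(D(v+1))^h$. The procedure $\Find_0$ checks whether $\rho$ falsifies a clause. For $h\geq 1$ we put $\Find_h(\rho)=\Grow(\rho,D-1)$, where $\Grow(\rho,j)$ executes the first applicable step below.
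\begin{enumerate}
\item If $\rho$ falsifies a clause, return a leaf.
\item If $\Find_{h-1}(\rho\cup\{x=\beta\})$ succeeds for some unset variable $x$ and some bit $\beta$, take the first such pair and query $x$. Attach the tree found on one side and the result of $\Grow(\rho\cup\{x=1-\beta\},j)$ on the other. Fail if this call fails.
\item Try all unset $x$ and all $j_0,j_1\geq 1$ with $j_0+j_1=j$. If $\Grow(\rho\cup\{x=\beta\},j_\beta)$ succeeds for both $\beta$, query $x$ and attach the two results. Fail if no choice works.
\end{enumerate}

Let $U=D^{h-1}$. We claim, by induction on the number of unset variables, that $\Grow(\rho,j)$ succeeds if $\Tree(F|_\rho)\leq (j+1)U$. Step 2 preserves this assumption. If we reach step 3, then the root of an optimal refutation has subtrees of sizes $t_0,t_1>U$. The integers $\lceil t_\beta/U\rceil-1$ are positive and their sum is less than $(t_0+t_1)/U\leq j+1$. Hence some choice of $j_0,j_1$ has $t_\beta\leq(j_\beta+1)U$ for both $\beta$, and it works.

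The calls of $\Grow$ which contribute to the output form a union of at most $j$ paths, with at most $v$ trees attached to each in step 2. So the output has at most $j(vS_{h-1}+1)\leq S_h$ leaves. Before $j$ decreases, a call performs step 2 at most $v$ times and step 3 at most once. This takes $O(v^2)$ calls of $\Find_{h-1}$ and at most $2vD$ calls of $\Grow$ with smaller $j$. Therefore $\Find_c$ runs in time $(D|F|)^{O(cD)}$.

We run $\Find_c(\emptyset)$ for $D=2,3,\ldots$ until it succeeds, which happens for some $D\leq 2n^{1/c}$. The output has size at most $2^cn^{c+1}$. This is at most $n^{c+2}$ unless $|F|<2^c$, in which case we use exhaustive search instead.
\end{proof}

\subsection{Layered Automata and Fingerprints.}
A \emph{layered automaton} has its states arranged in levels $0,1,\ldots,N$, with a distinguished root at level $0$. For a state $g$ at level $i<N$ and a letter $\beta\in\{0,1\}$, the state $\delta(g,\beta)$ lies at level $i+1$. We extend $\delta$ to words and to sets of states in the usual way. Words of length $N$ are identified with assignments to the variables of $\phi$. We use two kinds of layered automata.

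The \emph{clause automaton} $T_C$ has two states on every level, which record whether the letters read so far make some literal of the clause $C$ true. An assignment leads from the root to a particular state $\acc_C$ at level $N$ if and only if it satisfies $C$. This is a version of the tree-gadget of~\cite{GS}.

For a word $u=u_1\ldots u_i$ with $i\leq N$, let $f_u=u_1+u_2X+\cdots+u_iX^{i-1}$. Over any field, distinct words of the same length give distinct polynomials of degree less than $N$. Fix a prime $q$ and an integer $s\geq 1$. The \emph{fingerprint} of $f\in\F_q[X]$ at $a\in\F_q$ is the vector of formal derivatives
$$J_a(f)=\bigl(f(a),f'(a),\ldots,f^{(s-1)}(a)\bigr)\in\F_q^s.$$
The \emph{fingerprint automaton} $H_a^{q,s}$ has a copy of $\F_q^s$ on every level, and its root is the zero vector. Reading $\beta$ at level $i$ adds $\beta J_a(X^i)$ to the current vector, so a word $u$ leads from the root to the vector $J_a(f_u)$ at level $|u|$.

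\begin{definition}
The pair $(q,s)$ is \emph{$(K,L)$-recoverable} if, for every $S\subseteq \F_q\times\F_q^s$ with $|S|<K$, at most $L$ polynomials $f\in\F_q[X]$ of degree less than $N$ satisfy $(a,J_a(f))\in S$ for all $a\in\F_q$.
\end{definition}

\subsection{Gadgets.}\label{subsec:gadgets}
A \emph{gadget} is a CNF formula $G$ with a distinguished set of variables, called \emph{exits}, such that every satisfying assignment of $G$ sets some exit to $1$. For a set $A$ of exits, $G[A]$ denotes $G$ with all variables in $A$ set to $0$.

\begin{definition}
Let $\ell,t,K$ be positive integers. A gadget $G$ is \emph{$(\ell,t)$-easy} if there is a set $A$ of at most $\ell$ exits such that $G[A]$ has a refutation of size at most $t$. It is \emph{$K$-hard} if $G[A]$ is satisfiable for every set $A$ of fewer than $K$ exits.
\end{definition}

A gadget can be put in 3-CNF by \emph{splitting} every clause $l_1\vee\cdots\vee l_m$ with $m>3$ into the clauses $l_1\vee l_2\vee \xi_2$, \ $\neg \xi_2\vee l_3\vee \xi_3$, \ldots, $\neg \xi_{m-2}\vee l_{m-1}\vee l_m$, where the $\xi_i$ are new variables. The size grows by a factor of at most $3$. The satisfying assignments of the old formula are exactly the restrictions of those of the new one, so we get a gadget with the same exits, and $K$-hardness is preserved. A leaf which falsifies $l_1,\ldots,l_m$ can be continued by unit propagation with at most $m$ leaves. Hence an $(\ell,t)$-easy gadget $G$ becomes $(\ell,t|G|)$-easy.

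\section{Simple Hardness Result}\label{sec:simple}
We first prove a weak form of the main theorem. Its proof contains the entire construction, and the later sections only change the parameters and sharpen the analysis.

\begin{theorem}\label{thm:simple}
Let $\eps\in(0,1)$. If $\TreeAppx(2-\eps)$ is solvable in polynomial time, then $\PTIME=\NP$.
\end{theorem}

\subsection{Idea.}
We turn $\phi$ into a gadget $G_\phi$ such that:
\begin{enumerate}
\item if $\phi$ is satisfiable then $G_\phi$ is $(\ell,t)$-easy,
\item if $\phi$ is not satisfiable then $G_\phi$ is $K$-hard, with $K$ much larger than $\ell$.
\end{enumerate}
The gadget describes a pruned copy of the binary tree of all assignments. It claims that every assignment left in this tree falsifies $\phi$, and that the tree is cut below a word only if one of the fingerprints of that word is marked by an exit. A satisfying assignment refutes the claim unless a fingerprint of one of its prefixes is marked. The nodes of the tree are stored under short hash values, which keeps the formula small. As long as few fingerprints are unmarked, few nodes remain, and some hash function keeps them apart.

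Both $t$ and $|G_\phi|$ will be larger than $K$, so a single gadget gives no useful gap. We therefore combine about $d$ copies in such a way that a refutation has to find a marked exit in each. Only the branches which find one continue to the next copy. The resulting sizes are roughly $t\ell^d$ and $K^d$, and for large $d$ the factor $t$ no longer matters. Thus $\log\ell/\log K$ plays the role of the amortized free bit complexity, and its inverse is the exponent we obtain.

\subsection{Construction.}
The gadget depends on two primes $p,q$ and an integer $s\geq1$. Let $Q$ be the disjoint union of the automata $T_C$, for the clauses $C$ of $\phi$, and the automata $H_a=H^{q,s}_a$, for $a\in\F_q$. Let $R$ be the set of their roots. For a word $u$, the set $\delta(R,u)$ contains exactly one state of each of these automata. Let $B$ be the disjoint union of the automata $H^{p,1}_\sigma$, for $\sigma\in\F_p$, and let $r_\sigma$ be the root of $H^{p,1}_\sigma$. The states of $B$ serve as names of words.

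The variables, with their intended meanings, are:
\begin{itemize}
\item $e_\sigma$ for $\sigma\in\F_p$: a word $u$ is named $\delta(r_\sigma,u)$,
\item $y_{b,g}$ for $b\in B$ and $g\in Q$ on the same level: the word named $b$ leads from $R$ to $g$,
\item $h_{b,a}$ for $b\in B$ on a level less than $N$ and $a\in\F_q$: the tree is cut below $b$ on account of $H_a$,
\item $z_g$ for every state $g$ of some $H_a$ on a level less than $N$: the state $g$ is marked.
\end{itemize}
The exits are the $Nq^{s+1}$ variables $z_g$. The clauses are the following, for all choices of indices for which the variables exist:
\begin{align}
&\textstyle\bigvee_{\sigma} e_\sigma, \tag{G1}\\
&e_\sigma\to y_{r_\sigma,r} &&\text{for } r\in R, \tag{G2}\\
&y_{b,g}\wedge h_{b,a}\to z_g &&\text{for } g\in H_a, \tag{G3}\\
&y_{b,g}\to y_{\delta(b,\beta),\delta(g,\beta)}\vee\textstyle\bigvee_{a}h_{b,a} &&\text{for } \beta\in\{0,1\}, \tag{G4}\\
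&\textstyle\bigvee_{C}\neg y_{b,\acc_C} &&\text{for $b$ on level $N$}, \tag{G5}\\
&\textstyle\bigvee_{g} z_g. \tag{G6}
\end{align}
By (G6) this is a gadget. We obtain $G_\phi$ by splitting its long clauses. It can be constructed in time polynomial in $N$, $p$ and $q^s$.

Next we describe the repetition. Let $G$ be any gadget in 3-CNF and let $d\geq 2$. The formula $F(G,d)$ speaks about $d+1$ \emph{pigeons} and the \emph{holes} $1,\ldots,d$. Each pigeon owns a separate copy of $G$. For every exit $z$ of this copy it also owns the variables $x_{z,1},\ldots,x_{z,d}$ and $o_{z,0},\ldots,o_{z,d}$, which we call the \emph{ports} of $z$. The clauses are:
\begin{itemize}
\item[(F1)] the clauses of all copies of $G$,
\item[(F2)] for every exit $z$, the clauses $z\to o_{z,0}$ and $\neg o_{z,d}$, and $o_{z,j-1}\to x_{z,j}\vee o_{z,j}$ for every hole $j$,
\item[(F3)] $\neg x_{z,j}\vee\neg x_{z',j}$, for every hole $j$ and all exits $z,z'$ owned by different pigeons.
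\end{itemize}
This is a 3-CNF formula of size $O(d^3|G|^2)$. It is unsatisfiable. Indeed, by (F1) and (F2) every pigeon has a true variable $x_{z,j}$, and two pigeons must use the same $j$, contrary to (F3).

\subsection{Properties of $G_\phi$.}
By Section~\ref{subsec:gadgets}, we can argue about the clauses (G1)--(G6) before splitting.

\begin{lemma}\label{lemma:easy}
If $\phi$ is satisfiable then $G_\phi$ is $(Nq,|G_\phi|^3)$-easy.
\end{lemma}

\begin{proof}
Let $w$ be a satisfying assignment and let $w_{\leq i}$ be its prefix of length $i$. Let $A$ consist of the exits $z_g$ with $g\in\delta(R,w_{\leq i})$ for some $0\leq i<N$. Then $|A|=Nq$. With these exits set to $0$, query the variables $e_\sigma$ one by one until the first answer $1$. If there is none, (G1) is falsified.

Suppose $e_\sigma=1$ and put $b_i=\delta(r_\sigma,w_{\leq i})$. We claim that unit propagation derives $y_{b_i,g}$ for all $i\leq N$ and all $g\in\delta(R,w_{\leq i})$. For $i=0$ this follows from (G2). Assume it holds for some $i<N$. For every $a$, the state $g$ of $H_a$ which belongs to $\delta(R,w_{\leq i})$ has $z_g=0$, so (G3) gives $h_{b_i,a}=0$. Now (G4) with $\beta=w_{i+1}$ gives the claim for $i+1$. Since $\delta(R,w)$ contains $\acc_C$ for every $C$, the clause (G5) for $b_N$ is falsified in the end.

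If there are $v$ variables, this refutation has at most $(p+1)(v+1)\leq|G_\phi|^2$ leaves. Splitting costs another factor of at most $|G_\phi|$.
\end{proof}

\begin{lemma}\label{lemma:hard}
Let $K,L$ be positive integers such that $(q,s)$ is $(K,L)$-recoverable, $K\leq q^{s+1}$ and $p>2N^2L^2$. If $\phi$ is not satisfiable then $G_\phi$ is $K$-hard.
\end{lemma}

\begin{proof}
Let $A$ be a set of fewer than $K$ exits. Call a word $u$ of length less than $N$ \emph{open} if $z_g\in A$ for all $q$ fingerprint states $g\in\delta(R,u)$. The exits in $A$ on a fixed level correspond to a subset of $\F_q\times\F_q^s$ of size less than $K$, so there are at most $L$ open words of each length. Call a word of length at most $N$ \emph{live} if all its proper prefixes are open. The empty word is live, and there are at most $2L$ live words of each length.

There are at most $N\binom{2L}{2}\leq 2NL^2$ pairs of distinct live words $u,u'$ of equal length. For each pair, $f_u-f_{u'}$ has fewer than $N$ roots in $\F_p$. As $p>2N^2L^2$, some $\sigma\in\F_p$ is a root of none of these polynomials. Call $\delta(r_\sigma,u)$ the name of the live word $u$. Distinct live words have distinct names.

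We set the following variables to $1$, and all the others to $0$:
\begin{itemize}
\item $e_\sigma$ for the chosen $\sigma$, and all exits outside $A$,
\item $y_{b,g}$, if $b$ is the name of a live word $u$ and $g\in\delta(R,u)$,
\item $h_{b,a}$, if $b$ is the name of a live word $u$ and the state $g\in\delta(R,u)\cap H_a$ has $z_g\notin A$.
\end{itemize}
Clauses (G1) and (G2) hold by definition, and (G6) holds because $|A|<K\leq Nq^{s+1}$. Clauses (G3)--(G5) hold trivially if $b$ is not a name, so let $b$ be the name of a live word $u$, which is unique.

If $y_{b,g}=h_{b,a}=1$ and $g\in H_a$, then $g$ is the state in $\delta(R,u)\cap H_a$ and $z_g=1$. This gives (G3). If $y_{b,g}=1$ and all $h_{b,a}$ are $0$, then $u$ is open. Hence $u\beta$ is live, its name is $\delta(b,\beta)$, and $\delta(g,\beta)\in\delta(R,u\beta)$. This gives (G4). Finally, if $|u|=N$ then $u$ falsifies some clause $C$ of $\phi$, so $y_{b,\acc_C}=0$. This gives (G5). Thus $G_\phi[A]$ is satisfiable.
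\end{proof}

\subsection{Properties of $F(G,d)$.}\label{subsec:repetition}
In the upper bound, the number of surviving branches is raised to a power, while $t$ appears only once.

\begin{lemma}\label{lemma:upper}
If $G$ is $(\ell,t)$-easy then $\Tree(F(G,d))\leq (t+5)(\ell d)^{d+1}$.
\end{lemma}

\begin{proof}
Let $A$ witness that $G$ is easy. We process the pigeons in order. For the current pigeon, query its exits from $A$ until the first answer $1$. If there is none, finish with the refutation of $G[A]$. If $z=1$, query $x_{z,1},\ldots,x_{z,d}$ until the first answer $1$. If there is none, unit propagation in (F2) finishes with at most $d+2$ leaves. Otherwise the branch survives and moves on to the next pigeon. A branch which survives all $d+1$ pigeons falsifies a clause (F3).

Processing one pigeon creates at most $\ell d$ surviving branches and at most $t+\ell(d+2)\leq t+2\ell d$ leaves. Since $\ell d\geq2$, the total number of leaves is at most
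$$(\ell d)^{d+1}+(t+2\ell d)\sum_{i=0}^{d}(\ell d)^i\leq(\ell d)^{d+1}+2(t+2\ell d)(\ell d)^d\leq(t+5)(\ell d)^{d+1}.$$
This is the claimed bound.
\end{proof}

For the lower bound we must handle refutations which move freely between the pigeons. Assume that $G$ is $K$-hard. For a set $Y$ of satisfying assignments of $G$, consider the smallest set $A$ of exits such that every $\alpha\in Y$ sets some variable of $A$ to $1$, and let $\tau(Y)=\min(|A|,K)$. The function $\tau$ is monotone, it vanishes only on the empty set, and
$$\tau(Y\cup Y')\leq\tau(Y)+\tau(Y').$$
By $K$-hardness, its value on the set of all satisfying assignments is $K$.

Given a satisfying assignment $\alpha$ of $G$ and a hole $j$, we extend $\alpha$ to an assignment $\alpha[j]$ to all variables of one pigeon, by letting
$$x_{z,j'}=1\iff \alpha(z)=1\text{ and }j=j',\qquad o_{z,j'}=1\iff\alpha(z)=1\text{ and }j>j'.$$
It satisfies the clauses (F1) and (F2) of that pigeon. If two pigeons receive such assignments with different holes, the clauses (F3) between them are satisfied too.

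\begin{definition}
In a \emph{position}, every pigeon is either seated or standing. A seated pigeon has a fixed assignment $\alpha[j]$, and different seated pigeons have different holes. The other holes are \emph{free}. A standing pigeon $i$ has a nonempty set $Y_i$ of satisfying assignments of $G$.

A \emph{completion} on a set $I$ of pigeons gives every standing $i\in I$ an assignment $\alpha[j]$ with $\alpha\in Y_i$ and $j$ free, using different holes for different pigeons, and gives every seated $i\in I$ its fixed assignment. The position \emph{forces} a literal, or a conjunction of literals, to the value $\beta$ if it has this value under every completion on the set of pigeons owning its variables.

A \emph{refinement} of a position is obtained by replacing some sets $Y_i$ by nonempty subsets, and by seating some pigeons according to a completion.
\end{definition}

If $m$ pigeons stand then $m-1$ holes are free. In the \emph{initial position} all pigeons stand and every $Y_i$ consists of all satisfying assignments. We need two simple facts.
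\begin{itemize}
\item[(P1)] A forced value remains forced in every refinement. This is because a completion of a refinement is also a completion of the original position.
\item[(P2)] If at least three pigeons stand, then no clause of $F(G,d)$ has all its literals forced to $0$. Indeed, the clause involves at most two pigeons and at least two holes are free. So there is a completion on these pigeons, and it makes some literal of the clause true.
\end{itemize}

\begin{lemma}\label{lemma:lower}
If $G$ is $K$-hard then $\Tree(F(G,d))\geq K^{d-1}$.
\end{lemma}

\begin{proof}
Let the weight $W(\pi)$ of a position $\pi$ be the product of $\tau(Y_i)$ over its standing pigeons. We first show that if $\pi$ forces no value of a variable $\xi$, then it has refinements $\pi_0,\pi_1$ which force $\xi$ to $0$ and $1$, respectively, and satisfy $W(\pi)\leq W(\pi_0)+W(\pi_1)$. We allow $\pi_0$ to be absent, and then count its weight as $0$.

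The owner $i$ of $\xi$ must be standing. If $\xi$ belongs to its copy of $G$, we divide $Y_i$ according to the value of $\xi$ and use the subadditivity of $\tau$. Suppose $\xi$ is a port of an exit $z$. Some completion on $\{i\}$ sets $\xi$ to $1$, and we obtain $\pi_1$ by seating $i$ accordingly. We obtain $\pi_0$ by replacing $Y_i$ with $Y'=\{\alpha\in Y_i:\alpha(z)=0\}$, provided that this set is nonempty. The required inequality is then $\tau(Y_i)\leq\tau(Y')+1$. It holds because all assignments in $Y_i\setminus Y'$ set the single exit $z$ to $1$.

Now fix a refutation. We claim that if $\pi$ forces all the answers on the path to a node, then there are at least $W(\pi)/K^2$ leaves in the subtree of that node. We use induction from the leaves. If at most two pigeons stand, the bound is at most $1$ and there is nothing to prove. Otherwise, by (P2), the node is not a leaf, so it queries some variable $\xi$. If $\pi$ forces a value of $\xi$, we apply the claim to $\pi$ and the corresponding child. If not, then by (P1) we can apply it to $\pi_0$ and $\pi_1$ at the two children, and add the results.

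The initial position has weight $K^{d+1}$, so the claim at the root proves the lemma.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Fix a constant $d\geq2$ and assume $N\geq d$. Take $s=1$ and a prime $q\in[N^d,2N^d]$. Put $L=\lfloor q/N\rfloor$ and $K=\lceil Lq/2\rceil$, so that $N^{2d-2}\leq K\leq q^2$. The graphs of $L$ distinct polynomials of degree less than $N$ cover at least $Lq-N\binom L2\geq Lq/2$ points of $\F_q\times\F_q$. Hence $(q,1)$ is $(K,L)$-recoverable. Take a prime $p\in(2N^2L^2,4N^2L^2]$. Both primes exist by Bertrand's postulate and can be found by trial division.

The formula $F=F(G_\phi,d)$ is constructed in time $N^{O(d)}$, where the hidden constant does not depend on $d$. If $\phi$ is satisfiable, then Lemmas~\ref{lemma:easy} and~\ref{lemma:upper}, with $\ell d=Nqd\leq N^{d+3}$, give $|F|+\Tree(F)\leq N^{d^2+O(d)}$. If not, then Lemmas~\ref{lemma:hard} and~\ref{lemma:lower} give $\Tree(F)\geq N^{2(d-1)^2}$. For $d$ large enough this is a $(2-\eps)$-gap reduction.
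\end{proof}

\section{Hardness with Every Exponent}\label{sec:main}
We now prove the main result.

\begin{theorem}\label{thm:main}
For every constant $c\geq1$ there is a $c$-gap reduction. Consequently, tree-like resolution is automatable if and only if $\PTIME=\NP$, and the same is true when the inputs are restricted to 3-CNF formulas.
\end{theorem}

\subsection{Longer Fingerprints.}
The previous section stops at exponent $2$ because, for $s=1$, we have $\ell=Nq$ and $K\leq q^2$. Increasing $s$ makes the gadget larger, but leaves the number $\ell$ of surviving branches unchanged. By Lemma~\ref{lemma:upper} the size of the gadget is paid for only once, so we can afford a large $s$. We need $K$ to grow exponentially in $s$ while $q$ stays small. This is provided by the following lemma, a weak form of the result of Kalev and Ta-Shma~\cite{KT}. Its proof is given in Appendix~\ref{sec:recovery}.

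\begin{restatable}{lemma}{recovery}\label{lemma:recovery}
Let $N\geq2$ and $s\geq 1$, and let $q>sN^2$ be a prime. Then $(q,s)$ is $(N^s,sN^{s+1})$-recoverable.
\end{restatable}

\subsection{Construction.}
Let $2\leq d\leq N$. We take
$$s=d,\qquad K=N^d,\qquad L=dN^{d+1},$$
a prime $q\in(dN^2,2dN^2]$ and a prime $p\in(2N^2L^2,4N^2L^2]$. With these parameters we build the gadget $G_\phi$ of Section~\ref{sec:simple}, and put $F_{\phi,d}=F(G_\phi,d)$.

\subsection{Properties of $F_{\phi,d}$.}
The exponent in the satisfiable case is now linear in $d$, while the one in the unsatisfiable case is still quadratic.

\begin{lemma}\label{lemma:summary}
There is an absolute integer constant $\gamma\geq 1$ with the following property. For all $2\leq d\leq N$, the unsatisfiable 3-CNF formula $F_{\phi,d}$ can be constructed in time $N^{O(d)}$, and:
\begin{itemize}
\item if $\phi$ is satisfiable then $|F_{\phi,d}|+\Tree(F_{\phi,d})\leq N^{\gamma d}$,
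\item if $\phi$ is not satisfiable then $G_\phi$ is $N^d$-hard and $\Tree(F_{\phi,d})\geq N^{d(d-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $q\leq 2N^3\leq N^4$, $L\leq N^{d+2}$ and $p\leq N^{2d+8}$. So $p$ and $q^s$ are $N^{O(d)}$, and the same bound holds for $|G_\phi|$, for $|F_{\phi,d}|$ and for the construction time.

If $\phi$ is satisfiable, we apply Lemmas~\ref{lemma:easy} and~\ref{lemma:upper} with $\ell d=Nqd\leq N^6$, and get
$$\Tree(F_{\phi,d})\leq(|G_\phi|^3+5)\,N^{6(d+1)}=N^{O(d)}.$$
If $\phi$ is not satisfiable, then Lemma~\ref{lemma:recovery} and the inequality $K\leq q^{s+1}$ let us apply Lemma~\ref{lemma:hard}. So $G_\phi$ is $N^d$-hard, and Lemma~\ref{lemma:lower} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c$ is an integer. Take $d=\gamma c+2$, make $N\geq d$, and output $F_{\phi,d}$ together with $n_0=N^{\gamma d}$. This takes polynomial time, as $d$ is a constant. Since $d(d-1)>\gamma cd$, Lemma~\ref{lemma:summary} shows that it is a $c$-gap reduction. Hence a polynomial time algorithm for any $\TreeAppx(c)$, even one that works only on 3-CNF formulas, implies $\PTIME=\NP$. The converse was noted in Section~\ref{sec:preliminaries}.
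\end{proof}

The degree of the reduction is linear in $c$, which matches Proposition~\ref{prop:algorithm}.

\begin{corollary}\label{cor:tradeoff}
Suppose that, for some $\eta>0$, 3-SAT cannot be solved in time $2^{O(N^\eta)}$. Then there is $\eta'>0$ such that, for every integer $c\geq1$, $\TreeAppx(c)$ cannot be solved in time $2^{O(n^{\eta'/c})}$.
\end{corollary}

\begin{proof}
In the reduction above $d\leq3\gamma c$, so $n_0\leq N^{3\gamma^2c}$. For $\eta'=\eta/(3\gamma^2)$ we get $n_0^{\eta'/c}\leq N^\eta$.
\end{proof}

Under the same hypothesis, no single polynomial time reduction has a superpolynomial gap. If one did, with $n_0\leq N^\kappa$, then Proposition~\ref{prop:algorithm} would decide 3-SAT in time $2^{O(N^{\kappa/c}\log N)}$ for every $c$.

\begin{remark}
As observed by Gl\"aser and Pfetsch~\cite{GP}, such results carry over to branch-and-bound for 0/1 linear programs with branching on variables. Write the clauses as linear inequalities. Every refutation is a branch-and-bound tree. Conversely, unit propagation falsifies a clause at every leaf of a branch-and-bound tree, since otherwise setting the remaining variables to $1/2$ would give a feasible point. The two optimal sizes thus differ by a factor of at most $|F|+1$. By Theorem~\ref{thm:main}, unless $\PTIME=\NP$, no polynomial time branching rule always produces a tree of size polynomial in the sizes of the program and of its smallest tree.
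\end{remark}

\section{Hardness for $k$-DNF Resolution}\label{sec:resk}
One might hope to avoid Theorem~\ref{thm:main} by letting the algorithm branch on short conjunctions instead of single variables. We show that this does not help, even if its output is compared only with the best ordinary refutation. Below, $\Tree_k(F)$ is the least number of leaves in a tree-like $\Res(k)$ refutation of $F$.

\begin{theorem}\label{thm:resk}
For all integers $k,c\geq1$ there is a $c$-gap reduction in which $\Tree_k(F)>n_0^c$ whenever $\phi$ is not satisfiable. Consequently, for every fixed $k$, tree-like $\Res(k)$ is automatable if and only if $\PTIME=\NP$.
\end{theorem}

\subsection{The System $\Res(k)$.}
A \emph{term} is a conjunction of at most $k$ literals, and a line of a $\Res(k)$ proof is a disjunction of terms. The axioms are the clauses of $F$ and the lines $x\vee\neg x$. There are three rules:
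\begin{itemize}
\item \emph{weakening}: add terms to a line, or replace a term by a nonempty part of it,
\item \emph{conjunction}: from $\Gamma\vee\theta$ and $\Delta\vee\theta'$ derive $\Gamma\vee\Delta\vee(\theta\wedge\theta')$, if $\theta\wedge\theta'$ is a term,
\item \emph{cut}: from $\Gamma\vee\theta$ and $\Delta\vee\neg l_1\vee\cdots\vee\neg l_m$, where $\theta=l_1\wedge\cdots\wedge l_m$, derive $\Gamma\vee\Delta$.
\end{itemize}
A refutation derives the empty line, and it is tree-like if every occurrence of a line is used as a premise at most once. Resolution steps are cuts, so $\Tree_k(F)\leq\Tree(F)$. Automatability is defined as before, with $\Tree_k$ in place of $\Tree$.

\subsection{Properties of $F(G,d)$ in $\Res(k)$.}
Let $G$ be $K$-hard. We keep the positions of Section~\ref{subsec:repetition} but change their weight, because a term may involve $k$ pigeons and $k$ ports. For a nonempty set $Y$ put
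$$\omega(Y)=\frac{\tau(Y)+k}{k+1},\qquad\text{so that}\qquad 1\leq\omega(Y)\leq\Lambda:=\frac{K+k}{k+1}.$$
For a position $\pi$ let $W_k(\pi)$ be the product of $\omega(Y_i)^{1/k}$ over its standing pigeons.

\begin{lemma}\label{lemma:split}
If a position $\pi$ forces no value of a term $\theta$, then it has refinements $\pi_0,\pi_1$ which force $\theta$ to $0$ and $1$, respectively, and satisfy $W_k(\pi)\leq W_k(\pi_0)+W_k(\pi_1)$.
\end{lemma}

\begin{proof}
Let $\theta_i$ be the part of $\theta$ owned by pigeon $i$. Fix a completion which makes $\theta$ true. Let $I$ be the set of pigeons $i$ occurring in $\theta$ for which $\theta_i$ is not forced to $1$. Then $1\leq|I|\leq k$, and all pigeons in $I$ stand.

Take $i\in I$, and consider those $\alpha\in Y_i$ which set to $0$ every exit having a port in $\theta_i$. For such $\alpha$, the value of $\theta_i$ under $\alpha[j]$ does not depend on $j$. Divide these assignments into $Y_i^0$ and $Y_i^1$ according to that value. There are at most $k$ exits with a port in $\theta_i$, and each remaining assignment in $Y_i$ sets one of them to $1$. Therefore
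$$\tau(Y_i)\leq\tau(Y_i^0)+\tau(Y_i^1)+k.$$
Put $\omega_i^\beta=\omega(Y_i^\beta)$ if $Y_i^\beta\neq\emptyset$, and $\omega_i^\beta=1$ otherwise. In both cases $(\tau(Y_i^\beta)+k)/(k+1)\leq\omega_i^\beta\leq\omega(Y_i)$. It follows that $\omega_i^0+\omega_i^1\geq\omega(Y_i)$. Let $i^*\in I$ minimize the ratio $\omega_i^1/\omega(Y_i)$, and let $\lambda\leq1$ be the minimum.

To obtain $\pi_1$, for every $i\in I$ replace $Y_i$ by $Y_i^1$ if this set is nonempty, and otherwise seat $i$ as in the fixed completion. Then $\pi_1$ forces every $\theta_i$, and hence $\theta$, to $1$. Moreover,
$$W_k(\pi_1)\geq\lambda^{|I|/k}\,W_k(\pi)\geq\lambda W_k(\pi).$$
To obtain $\pi_0$, change only the pigeon $i^*$. Replace $Y_{i^*}$ by $Y_{i^*}^0$ if this set is nonempty, and otherwise seat $i^*$ so that $\theta_{i^*}$ is false, which is possible because $i^*\in I$. Then $\pi_0$ forces $\theta$ to $0$, and
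$$W_k(\pi_0)\geq(1-\lambda)^{1/k}\,W_k(\pi)\geq(1-\lambda)W_k(\pi).$$
Adding the two inequalities finishes the proof.
\end{proof}

\begin{lemma}\label{lemma:lowerk}
If $G$ is $K$-hard and $d>k$, then $\Tree_k(F(G,d))\geq\bigl(K/(k+1)\bigr)^{(d-k)/k}$.
\end{lemma}

\begin{proof}
Fix a tree-like $\Res(k)$ refutation. Say that a position \emph{falsifies} a line if it forces all terms of the line to $0$, and put $V(\pi)=W_k(\pi)/\Lambda^{(k+1)/k}$. We claim that if $\pi$ falsifies a line, then the derivation of this line has at least $V(\pi)$ leaves. The proof is by induction on the derivation.

Call a position \emph{small} if at most $k+1$ pigeons stand in it. A small position has $V(\pi)\leq1$, so its bound holds for every derivation whatsoever. Assume that $\pi$ is not small. By (P2) the line is not a clause of $F(G,d)$. It is not $x\vee\neg x$ either, since there is a completion on the owner of $x$. If the line is obtained by weakening, then $\pi$ falsifies the premise and we are done.

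In the remaining two cases let $\theta$ be the distinguished term of the first premise. Let $\pi'$ be $\pi$ or one of its refinements. By (P1), $\pi'$ falsifies the conclusion. So if $\pi'$ forces $\theta$ to $0$, it falsifies the first premise.

If $\pi'$ forces $\theta$ to $1$ and is not small, then it falsifies the second premise. To see this, note that more than $k$ holes are free, so a completion on some of the pigeons of a term extends to all of them. For a cut, we extend a completion on the owner of a literal $l_i$ to the pigeons of $\theta$, and find that $l_i$ is true. For a conjunction, we extend a completion on the pigeons of $\theta'$ to those of $\theta\wedge\theta'$. There $\theta$ is true and $\theta\wedge\theta'$ is false, so $\theta'$ is false.

Hence, whenever $\pi'$ forces $\theta$ to $0$, the derivation of the first premise has at least $V(\pi')$ leaves, and whenever it forces $\theta$ to $1$, the same holds for the second premise. If $\pi$ itself forces a value of $\theta$, this proves the claim. Otherwise we add the bounds for the two positions given by Lemma~\ref{lemma:split}.

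The initial position falsifies the empty line and has $V=\Lambda^{(d-k)/k}$. As $\Lambda\geq K/(k+1)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resk}]
Take $d=k(2\gamma c+2)$, make $N\geq d$, and output $F=F_{\phi,d}$ and $n_0=N^{\gamma d}$. If $\phi$ is satisfiable, then $|F|+\Tree_k(F)\leq|F|+\Tree(F)\leq n_0$ by Lemma~\ref{lemma:summary}. If not, then $G_\phi$ is $N^d$-hard. Since $N^d/(k+1)\geq N^{d/2}$, Lemma~\ref{lemma:lowerk} gives
$$\Tree(F)\geq\Tree_k(F)\geq N^{d(2\gamma c+1)/2}>n_0^c.$$
If an algorithm automates tree-like $\Res(k)$ in time $n^c$, then it returns a refutation of $F$ within $n_0^c$ steps exactly when $\phi$ is satisfiable, so $\PTIME=\NP$. Conversely, if $\PTIME=\NP$ then a shortest refutation can be found by trying the size bounds in turn.
\end{proof}

\appendix

\section{Multiplicity Codes and List Recovery}\label{sec:recovery}
The fingerprints $J_a(f)$, for $a\in\F_q$, form the encoding of $f$ in a multiplicity code. We prove the bound used in Section~\ref{sec:main} by the method of Kalev and Ta-Shma~\cite{KT}, who build on the work of Kopparty~\cite{Kopparty}. All the polynomials to be counted solve one differential equation, and a solution is determined by a suitable initial condition.

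\recovery*

\begin{proof}
Let $S\subseteq\F_q\times\F_q^s$ with $|S|<N^s$. Let $\mathcal F$ be the set of polynomials $f$ of degree less than $N$ with $(a,J_a(f))\in S$ for all $a$. For $P\in\F_q[Z_0,\ldots,Z_{s-1}]$ write
$$P[f]=P(f,f',\ldots,f^{(s-1)})\in\F_q[X].$$
If $P$ has degree less than $N$ in every variable and $f\in\mathcal F$, then $P[f]$ has degree at most $s(N-1)^2<q$. In that case $P[f]$ is either the zero polynomial or is nonzero at some point of $\F_q$.

There are $N^s>|S|$ monomials of degree less than $N$ in every variable. So some nonzero linear combination $P_0$ of them vanishes on the second component of every element of $S$. For $f\in\mathcal F$ the polynomial $P_0[f]$ vanishes on all of $\F_q$, and hence is zero.

As long as $P_i$ is not constant, let $m_i$ be the largest index of a variable occurring in it, and put $P_{i+1}=\partial P_i/\partial Z_{m_i}$. All exponents are smaller than the prime $q$, so $P_{i+1}\neq0$. The total degree drops in every step, so after at most $sN$ steps we reach a nonzero constant. Consequently, for each $f\in\mathcal F$ there are an index $i<sN$ and a point $a\in\F_q$ such that
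$$P_i[f]=0\qquad\text{and}\qquad P_{i+1}[f](a)\neq0.$$

We claim that $i$ and the pair $(a,J_a(f))\in S$ determine $f$. Write $m=m_i$. Differentiating the identity $P_i[f]=0$ exactly $r\geq1$ times gives
$$P_{i+1}[f]\cdot f^{(m+r)}=U_r\bigl(f,f',\ldots,f^{(m+r-1)}\bigr),$$
where the polynomial $U_r$ depends only on $P_i$ and $r$. For $r=1$ this is the chain rule. When we differentiate the identity for $r$, the only summand containing $f^{(m+r+1)}$ is $P_{i+1}[f]\cdot f^{(m+r+1)}$, which gives the identity for $r+1$.

Now evaluate at $a$. The vector $J_a(f)$ contains $f(a),\ldots,f^{(m)}(a)$ and determines the nonzero number $P_{i+1}[f](a)$. The identities for $r=1,2,\ldots$ then determine all further derivatives of $f$ at $a$. Since $\deg f<N<q$, Taylor's formula recovers $f$ from them. This proves the claim, and so $|\mathcal F|\leq sN|S|\leq sN^{s+1}$.
\end{proof}

\end{document}
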